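\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tl}{\widetilde{\lambda}}
\newcommand{\tw}{\widetilde{w}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\pst}{p_{\mathrm{St}}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Threshold solutions to mass-subcritical NLS]
{Self-similar decay of threshold solutions\\ to the focusing mass-subcritical nonlinear Schr\"odinger equation}
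\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Masaki proved that the focusing mass-subcritical nonlinear Schr\"odinger equation has a non-scattering solution of minimal size in a weighted $L^2$ space, and that it is not a standing wave. We find the asymptotic rates of this solution when the data are in $\F H^1$ and the power $p$ is close to the mass-critical one. It decays exactly at the self-similar rate and scatters in $L^2$, while its critical weighted norm grows like $\sqrt{\log t}$. No symmetry is assumed. The result is unconditional in one dimension. In higher dimensions it uses the spectral property of Merle and Rapha\"el, which has a numerically assisted proof up to dimension ten. The main new tool is a monotonicity formula in similarity variables, which is integrated backward from the time when a solution starts to scatter.
\end{abstract}
\maketitle

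\section{Introduction}
We study the long time behavior of solutions to
\begin{equation}\tag{NLS}\label{NLS}
i\partial_t u+\Delta u=-|u|^{p-1}u,\quad (t,x)\in\R^{1+N},\qquad u(0)=u_0\in\F H^1 .
\end{equation}
Here $N\ge1$, $\F H^1=\{f\in L^2: xf\in L^2\}$, and $\pst<p<1+\frac4N$, where $\pst$ is the positive root of $Np^2-(N+2)p-2$. Put $U(t)=e^{it\Delta}$ and $s_c=\frac2{p-1}-\frac N2>0$. The problem is globally well-posed, with $U(-t)u(t)$ continuous in $\F H^1$ (see \cite{NO,Ma1}). It is invariant under the scaling $u\mapsto\lambda^{\frac2{p-1}}u(\lambda^2t,\lambda x)$, which preserves
\[
\ell(u_0)=\norm{u_0}_2^{1-s_c}\norm{xu_0}_2^{s_c}
\quad\text{and}\quad \norm{u_0}_{\F\dot H^{s_c}}=\norm{|x|^{s_c}u_0}_2 .
\]
Let $S_+$ be the set of data for which $U(-t)u(t)$ converges in $\F H^1$ as $t\to\infty$, and let
\[
\ell_c=\inf\{\ell(f): f\in\F H^1\setminus S_+\}.
\]

In the mass-critical case $p=1+\frac4N$, the smallest non-scattering solution is the ground state \cite{Do}. Masaki \cite{Ma1,Ma2} discovered that this is no longer so for smaller powers. The infimum $\ell_c$ is attained, and so is its analogue for the $\F\dot H^{s_c}$ norm. But data of negative energy, and standing waves in particular, lie strictly above the threshold. Thus the boundary of scattering is governed by some other dynamics, which the compactness argument does not identify. Killip, Masaki, Murphy and Visan \cite{KMMV} showed that the critical weighted norm of a non-scattering solution is unbounded. See \cite{Ma3} for related minimization problems. To our knowledge, the rate of decay of a minimal solution has not been determined for any $p$.

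In this article we show that, for $p$ near $1+\frac4N$, the rate is the self-similar one. It lies strictly between the rate of a free wave and that of a soliton.

Small self-similar solutions with infinite mass were constructed in \cite{CW}. The works closest to ours concern blowup. Merle and Rapha\"el \cite{MR1,MR2,MR3} described mass-critical blowup near the ground state. Merle, Rapha\"el and Szeftel \cite{MRS} constructed an open set of self-similar blowup solutions for slightly supercritical powers, by balancing the gain of mass under rescaling against radiation; see also \cite{BMR,Li}. The same balance is at work here. However, we cannot prepare the data, since the solution is handed to us by a minimization problem. It is also unstable, as arbitrarily close data scatter.

\subsection{Main results}
Throughout the paper, $Q$ is the \emph{mass-critical} ground state, that is, the positive radial $H^1$ solution to $\Delta Q-Q+Q^{1+4/N}=0$. Put $m_0=\norm{Q}_2^2$ and $\Lambda=\frac N2+z\cdot\nabla$. For $\eps=\eps_1+i\eps_2\in H^1$, let
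\begin{gather*}
\norm{\eps}_*^2=\int(|\nabla\eps|^2+e^{-|z|}|\eps|^2)\,dz,\\
H(\eps)=\int|\nabla\eps|^2+\frac2N\int Q^{\frac4N-1}(z\cdot\nabla Q)\Big(\big(1+\tfrac4N\big)\eps_1^2+\eps_2^2\Big).
\end{gather*}
The \emph{spectral property} of Merle and Rapha\"el is the following statement.
\begin{quote}
(SP) There is $c>0$ such that $H(\eps)\ge c\norm{\eps}_*^2$ whenever $\eps_1$ is orthogonal to $Q,\Lambda Q,z_jQ$ and $\eps_2$ is orthogonal to $\Lambda Q,\Lambda^2Q,\partial_jQ$ for $1\le j\le N$.
\end{quote}
It is proved in \cite{MR1} for $N=1$. Numerically assisted proofs are given in \cite{FMR,YRZ} for $2\le N\le10$.

For $\delta>0$, set $B_\delta=\{f\in\F H^1:\ell(f)^2<m_0+\delta\}$. Let $\cU_\delta$ be the connected component of $0$ in $S_+\cap B_\delta$, and let $\overline{\cU_\delta}$ be its closure in $B_\delta$. We call an element of $\overline{\cU_\delta}\setminus S_+$ a \emph{threshold datum}.

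\begin{theorem}\label{thm1}
Suppose that $N=1$, or that $N\ge2$ and (SP) holds. There exist $\delta>0$ and $p_0<1+\frac4N$ such that, for $p_0<p<1+\frac4N$, the solution with any threshold datum has the following properties as $t\to\infty$.
\begin{enumerate}
\item For $p+1\le q<\frac{2N}{(N-2)_+}$, and also for $q=\infty$ if $N=1$,
\[
\norm{u(t)}_{q}\sim t^{-\frac1{p-1}+\frac N{2q}} .
\]
\item $\norm{xU(-t)u(t)}_2\sim t^{\frac{1-s_c}2}$ and $\norm{U(-t)u(t)}_{\F\dot H^{s_c}}\sim\sqrt{\log t}$.
\item There is $u_+\in L^2$ such that $\norm{u(t)-U(t)u_+}_2\sim t^{-s_c/2}$. Moreover,
\[
\int_{|x|\ge\varrho}|u_+|^2dx\sim\varrho^{-2s_c}\quad\text{as }\varrho\to\infty .
\]
\end{enumerate}
Here $\sim$ means that the ratio stays between two positive constants.
\end{theorem}

The upper bounds come from an estimate which is uniform up to the threshold.

\begin{theorem}\label{thm2}
Let $N,\delta,p$ be as in Theorem \ref{thm1}. There is $C=C(N,p)$ such that
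\[
\norm{u(t)}_{p+1}\le Ct^{-\frac1{p-1}+\frac N{2(p+1)}},\qquad
\norm{xU(-t)u(t)}_2\le Ct^{\frac{1-s_c}2}
\]
for every nonzero $u_0\in\overline{\cU_\delta}$ and every $t\ge\norm{xu_0}_2^2/\norm{u_0}_2^2$.
\end{theorem}

\begin{corollary}\label{cor}
Let $N$ be as above and let $p<1+\frac4N$ be close enough to $1+\frac4N$. Then Theorem \ref{thm2} applies to all nonzero data with $\ell(u_0)\le\ell_c$. Every minimal non-scattering solution, that is, every solution with $u_0\notin S_+$ and $\ell(u_0)=\ell_c$, satisfies (1)--(3) of Theorem \ref{thm1}.
\end{corollary}

\begin{remark}
By (2), (3) and interpolation, a threshold solution scatters in $\F H^a$ for every $0\le a<s_c$. Scattering fails exactly at the critical weight. Lemma \ref{lem:mod} also shows that, up to a quadratic phase, the solution stays close to a copy of $Q$ of width comparable to $\sqrt t$.
\end{remark}

\begin{remark}
The minimal solution is not the only example. If $\varphi\in H^1\cap B_\delta$ has negative energy, then $\varphi\notin S_+$, and the first non-scattering point of the segment from $0$ to $\varphi$ is a threshold datum.
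\end{remark}

\begin{remark}
Our results have the following limits. The exponent $p_0$ is not explicit. We do not prove that the rescaled solution converges to a single profile. Corollary \ref{cor} concerns the minimization problem in $\F H^1$, which is posed in \cite{Ma1} and in the last section of \cite{Ma2}. The minimizer of the $\F\dot H^{s_c}$ norm in \cite{Ma2} is not known to lie in $\F H^1$ and is not covered.
\end{remark}

Let us describe the proof. In similarity variables the mass grows like $t^{s_c}$. We must show that the part of it which has not yet dispersed stays bounded. This is false for a soliton, so the proof has to use that the solution is a limit of scattering solutions. A similar point of view is familiar for the semilinear heat equation \cite{Gi}.

Section \ref{sec2} introduces the undispersed mass $\cN$ and states an a priori bound on it for scattering solutions. Section \ref{sec3} adapts the local virial estimate of \cite{MR1}. Section \ref{sec4} contains the monotonicity formula. It is a localized virial identity in the spirit of \cite{OT}, combined with the pseudo-conformal law, and it prevents a scattering solution from concentrating as a soliton does. In Section \ref{sec5} we show that the mass in excess of $m_0$ is then radiated faster than it is gained. The theorems are proved in Sections \ref{sec6} and \ref{sec7}.

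\section{Preliminaries}\label{sec2}
\subsection{Notation and known results}
We write
\[
\alpha=p-1,\quad r=p+1,\quad s=s_c,\quad \mu=\alpha s=2-\tfrac{N\alpha}2,\quad\theta=\tfrac N2-\tfrac Nr .
\]
As $s\to0$ we have $\mu\sim s$ and $\theta\to\frac N{N+2}>\frac14$. We first choose $\delta$ small, and then $s$ small depending on $\delta$. The symbol $\delta'$ stands for a quantity, changing from line to line, which can be made arbitrarily small by these choices. The symbol $o(1)$ refers to $s\to0$ with $\delta$ fixed. In Sections \ref{sec2}--\ref{sec5}, constants depend only on $N$ unless stated otherwise. The Fourier transform is unitary. We use the norm
\[
\norm{f}_Y=\norm{f}_{\dot H^{1/4}}+\norm{\nabla f}_2,\qquad H^1\hookrightarrow Y\hookrightarrow L^r .
\]

We need two facts on the mass-critical equation. The first is a standard consequence of the variational characterization of $Q$ (see \cite{We,MR1}).

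\begin{lemma}\label{lem:var}
Let $f\in H^1$ satisfy $\norm{f}_2^2\le m_0+5\delta$, $\norm{\nabla f}_2=\norm{\nabla Q}_2$ and $\int(|\nabla f|^2-\frac N{N+2}|f|^{2+4/N})\le\delta$. Then $\norm{f-e^{i\gamma}Q(\cdot-y_0)}_{H^1}\le\delta'$ for some $\gamma$ and $y_0$.
\end{lemma}

\begin{theorem}[\cite{MR2,MR3,Me}]\label{thm:MR}
Assume (SP). There is $\delta_*>0$ with the following property. If an $H^1$ solution to $i\partial_tv+\Delta v+|v|^{4/N}v=0$ with $\norm{v}_2^2\le m_0+\delta_*$ blows up at $T<\infty$, then $\sqrt{T-t}\,\norm{\nabla v(t)}_2$ is unbounded as $t\uparrow T$.
\end{theorem}

Kwak and Kwon \cite{KK} recently removed both (SP) and the mass restriction from Theorem \ref{thm:MR}. Thus (SP) is essential for us only in Section \ref{sec3}.

\subsection{Similarity variables}
We say that $u_0$ is \emph{normalized} if $\norm{u_0}_2=\norm{xu_0}_2$. Both norms then equal $\ell(u_0)$. Scaling with $\lambda=\norm{xu_0}_2/\norm{u_0}_2$ normalizes a datum, and this operation is continuous on $\F H^1$, including at $0$. For normalized $u_0\in B_\delta$, define $w$ by
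\[
u(t,x)=t^{-\frac1\alpha}e^{i\frac{|x|^2}{4t}}w\Big(\tau,\frac x{\sqrt t}\Big),\qquad\tau=\log t .
\]
Then $w\in C(\R,H^1)$ depends continuously on $u_0$, locally uniformly in $\tau$, and
\begin{equation}\label{w}
\cL w=-|w|^\alpha w,\qquad \cL=i\partial_\tau+\tfrac i2\Lambda+\Delta-\tfrac{is}2 .
\end{equation}
This equation is invariant under $w(\tau,y)\mapsto w(\tau,y+e^{\tau/2}y_1)$ for $y_1\in\R^N$. The function $v(1-e^{-\tau},z)=e^{(N/4-s/2)\tau}w(\tau,e^{\tau/2}z)$ is an $H^1$ solution to
\begin{equation}\label{v}
i\partial_tv+\Delta v+e^{\mu\tau}|v|^\alpha v=0 .
\end{equation}
Hence the energy and localized virial identities below are justified in the usual way \cite{Caz}. Writing $\fu(t)=U(-t)u(t)$, we have
\begin{equation}\label{dict}
\int m(x)|\fu(t)|^2dx=t^{-s}\int m(-2\sqrt t\,\xi)|\widehat w(\tau)|^2d\xi .
\end{equation}

Put $\rho=|w|^2$, $j=\Im(\overline w\nabla w)$ and
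\[
K=\norm{\nabla w}_2^2,\qquad P=\tfrac2r\norm{w}_r^r,\qquad E=K-P .
\]
Then
\begin{equation}\label{laws}
\partial_\tau\rho+\operatorname{div}(2j+\tfrac12y\rho)=s\rho,\qquad E'=-(1-s)E-\mu P .
\end{equation}
The second identity is the pseudo-conformal law. It shows that the quantity $t^{1-s}E=\frac14\norm{x\fu(t)}_2^2-\frac2rt^2\norm{u(t)}_r^r$ is nonincreasing for $t>0$. Since $\int x|\fu|^2dx$ is conserved, we obtain
\begin{equation}\label{init}
\norm{w}_2^2=e^{s\tau}\norm{u_0}_2^2,\qquad E\le Ce^{-(1-s)\tau},\qquad\Big|\int j\,dy\Big|\le Ce^{-(\frac12-s)\tau}.
\end{equation}

Let $V(\tau)$ be the propagator of $\cL$. It satisfies
\begin{equation}\label{lin}
\norm{V(\tau)f}_{\dot H^a}=e^{(s-a)\tau/2}\norm{f}_{\dot H^a}.
\end{equation}
The pair $(2/\theta,r)$ is admissible and $2/\theta\ge r$. Therefore, if $\cL f=F_1+F_2$ on an interval $I\ni\tau_1$ with $|I|\le2$, Strichartz' estimate gives
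\begin{equation}\label{str}
\norm{f}_{L^\infty(I,L^2)\cap L^r(I\times\R^N)}\lesssim\norm{f(\tau_1)}_2+\norm{F_1}_{L^1(I,L^2)}+\norm{F_2}_{L^{r'}(I\times\R^N)} .
\end{equation}
The same estimate holds for gradients.

\begin{lemma}\label{lem:small}
There is $\kappa>0$ such that, if $\norm{w(\tau_1)}_Y\le\kappa$, then
\[
\norm{w(\tau_1+1)}_Y\le e^{-1/10}\norm{w(\tau_1)}_Y,\qquad \sup_{\tau\ge\tau_1}\big(\norm{w(\tau)}_Y+P(\tau)\big)\le1 .
\]
Moreover, $u_0\in S_+$ if and only if
\[
\tau_*:=\inf\{\tau\ge0:\norm{w(\tau)}_Y\le\kappa\}<\infty .
\]
\end{lemma}
\begin{proof}
Let $d(\tau)=w(\tau)-V(\tau-\tau_1)w(\tau_1)$. On $[\tau_1,\tau_1+1]$, \eqref{str} yields
\[
\norm{d}_{L^\infty H^1}+\norm{\nabla d}_{L^r_{\tau,y}}\lesssim\norm{w}_{L^r_{\tau,y}}^\alpha\big(\norm{w}_{L^r_{\tau,y}}+\norm{\nabla w}_{L^r_{\tau,y}}\big).
\]
A continuity argument gives $\norm{d}_{L^\infty H^1}\lesssim\norm{w(\tau_1)}_Y^p$. The first assertion follows from \eqref{lin} and iteration. In particular, $\norm{w}_r$ decays exponentially if $\tau_*<\infty$. For $q_0=\frac{2\alpha r}{4-(N-2)\alpha}$ we have $\int_1^\infty\norm{u}_r^{q_0}dt=\int_0^\infty\norm{w}_r^{q_0}d\tau$, and finiteness of this integral implies $u_0\in S_+$ by \cite[Section 2]{Ma1}. Conversely, if $u_0\in S_+$, then $\norm{w}_Y\to0$ by \eqref{dict}.
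\end{proof}

\subsection{The undispersed mass}
Set $\nu=s^{20}$, $\omega(\xi)=\min(1,|\xi|/\nu)^{1/2}$ and
\[
\cN(f)=\int\omega|\widehat f|^2d\xi,\qquad\cN(\tau)=\cN(w(\tau)).
\]
Note that $\cN^{1/2}$ is a norm. Let $f^\flat$ and $f^\sharp$ be the parts of $f$ with frequencies $|\xi|\le\nu$ and $|\xi|>\nu$, respectively. If $\cN(f)\le2m_0$, then $\norm{f^\sharp}_2^2\le\cN(f)$ and $\norm{f^\flat}_{\dot H^a}\lesssim\nu^a$ for $a\ge\frac14$. By the inequalities of Sobolev, Hardy and Gagliardo--Nirenberg,
\begin{equation}\label{flat}
\norm{f^\flat}_Y+\norm{f^\flat}_r+\norm{|y|^{-1/4}f^\flat}_2\lesssim s^5,\qquad\norm{f}_r^r\lesssim\norm{\nabla f}_2^{2-\mu}+s^{10}.
\end{equation}

Let $m$ be radial, with $0\le m\le1$ and $m=1$ for $|x|\ge\varrho$. By conservation of mass, the nonlinearity contributes to the derivative of $\int m|\fu|^2$ only through $1-m$. H\"older's and Sobolev's inequalities give
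\begin{equation}\label{flux}
\Big|\frac d{d\tau}\int m|\fu|^2dx\Big|\lesssim t^{-s}\norm{w}_r^p\,\norm{|\xi|^\theta\widehat w}_{L^2(|\xi|\le\varrho/(2\sqrt t))}.
\end{equation}
We have $\cN(\tau)=t^s\int\omega(x/(2\sqrt t))|\fu|^2dx$, and the weight in this integral is nonincreasing in $t$. Therefore
\begin{equation}\label{N'}
\cN'\le s\cN+Cs^5(1+P)\cN^{1/2}.
\end{equation}

The following a priori bound is the core of the paper.

\begin{proposition}\label{prop:key}
Let $u_0\in B_\delta$ be normalized and let $\tau_*<\infty$. If $\cN\le m_0+4\delta$ on $[0,\tau_*]$, then $\cN\le m_0+3\delta$ on $[0,\tau_*]$.
\end{proposition}

In Sections \ref{sec3}--\ref{sec5} we assume its hypotheses and work on
\[
I_*=[\tau_0,\tau_*],\qquad\tau_0=10\log(1/s),
\]
supposing that $\tau_*>\tau_0$. By \eqref{init} and the definition of $\tau_*$,
\begin{equation}\label{Istar}
\norm{w}_Y\ge\kappa,\qquad E\le Cs^9,\qquad\Big|\Im\int\overline{w^\sharp}\,\nabla w\,dy\Big|\lesssim s^4\qquad\text{on }I_* .
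\end{equation}
For the last bound we used that the momentum of $w^\flat$ is $O(\nu)$. Section \ref{sec3} does not use that $\tau_*$ is finite.

\section{Modulation near the ground state}\label{sec3}
\begin{lemma}\label{lem:mod}
There are $C^1$ functions $\lambda>0$, $\gamma$ and $y_0$ on $I_*$ such that
\[
w(\tau,y)=\lambda^{-\frac2\alpha}e^{i\gamma}(Q+\eps)\Big(\tau,\frac{y-y_0}\lambda\Big),\qquad
(\eps_1,\Lambda Q)=(\eps_1,z_jQ)=(\eps_2,\Lambda^2Q)=0 .
\]
Write $\eps=\eps^\sharp+\eps^\flat$, where $\eps^\flat$ is the same rescaling of $w^\flat$. Then
\[
\norm{\eps^\sharp}_{H^1}+|\lambda^{2s}-1|\le\delta',\qquad\norm{\eps^\flat}_Y\lesssim s^5,\qquad K\sim P\sim\lambda^{-2}\gtrsim1 .
\]
\end{lemma}
\begin{proof}
By \eqref{flat} and interpolation, $\kappa\le\norm{w}_Y\lesssim K^{1/8}+K^{1/2}+s^5$. Hence $K\gtrsim1$. Choose $\lambda_1\lesssim1$ so that $f=\lambda_1^{2/\alpha}w^\sharp(\lambda_1\cdot)$ satisfies $\norm{\nabla f}_2=\norm{\nabla Q}_2$. Then
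\[
\norm{f}_2^2=\lambda_1^{2s}\norm{w^\sharp}_2^2\le m_0+5\delta,\qquad \int\big(|\nabla f|^2-\tfrac2r|f|^r\big)\le Cs^5
\]
by \eqref{flat} and \eqref{Istar}. Since $|f|^r\le\frac\mu2|f|^2+|f|^{2+4/N}$, Lemma \ref{lem:var} applies to $f$. It also gives $\lambda_1^{2s}\ge1-\delta'$. The orthogonality conditions are obtained from the implicit function theorem, because $(\Lambda Q,\Lambda Q)$, $(\partial_jQ,z_jQ)$ and $(Q,\Lambda^2Q)$ do not vanish. The remaining bounds follow by scaling.
\end{proof}

Define a new time $\sigma$ by $d\sigma=\lambda^{-2}d\tau$, and set
\[
\tl=e^{-\tau/2}\lambda,\quad \mathsf v=\lambda\big(y_0'-\tfrac12y_0\big),\quad
b=\frac{4(\eps_2,\Lambda Q)}{\norm{zQ}_2^2},\quad\iota=\frac{(\eps_1,|z|^2Q)}{\norm{zQ}_2^2}.
\]
Note that $|b|+|\iota|\lesssim\norm{\eps}_*\le\delta'$. The next estimate is that of \cite{MR1}, with an additional error $O(s)$.

\begin{proposition}\label{prop:lv}
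On $I_*$ we have $|(\log\tl)_\sigma|+|\gamma_\sigma|+|\mathsf v|\lesssim1$, and
\begin{gather}
b_\sigma\ge c\norm{\eps}_*^2-C(b^2+s),\label{lv1}\\
|(\log\tl+\iota)_\sigma+b|\lesssim\norm{\eps}_*^2+s .\label{lv2}
\end{gather}
\end{proposition}
\begin{proof}
Put $f=Q+\eps$, $\beta=-(\log\tl)_\sigma$ and $\widetilde\gamma=\gamma_\sigma-1$. Equation \eqref{w} becomes
\begin{equation}\label{f}
f_\sigma=i(\Delta f-f+|f|^\alpha f)-i\widetilde\gamma f-\beta\Lambda f+\mathsf v\cdot\nabla f+s(\lambda^2-\beta)f .
\end{equation}
Let $L_+=-\Delta+1-(1+\frac4N)Q^{4/N}$ and $L_-=-\Delta+1-Q^{4/N}$. Recall that
\[
L_+\Lambda Q=-2Q,\qquad L_-(|z|^2Q)=-4\Lambda Q,\qquad L_-(zQ)=-2\nabla Q .
\]
We expand $|f|^\alpha f$ to second order in $\eps$. After multiplication by $Q$, the remainder is $O(Q^{\alpha-a}|\eps|^{2+a}+Q^a|\eps|^{r-a})$, where $a=\min(1,\alpha/2)$. Every exponentially weighted $H^1$ norm of $\eps$ is bounded by a multiple of $\norm{\eps}_*$. Replacing $\alpha$ by $4/N$ in the coefficients costs $O(s)$. Consequently, when tested against functions of size $O(\langle z\rangle^CQ)$,
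\[
\Delta f-f+|f|^\alpha f=-L_+\eps_1-iL_-\eps_2+q(\eps)+O(\delta'\norm{\eps}_*^2+s),
\]
where $q$ is quadratic and $\Re q(\eps)=\frac2NQ^{\frac4N-1}((1+\frac4N)\eps_1^2+\eps_2^2)$.

Differentiating the orthogonality conditions, we find
\[
|\beta|+|\widetilde\gamma|+|\mathsf v|\lesssim\norm{\eps}_*+s,\qquad
|\mathsf v|\lesssim|(\eps_2,\nabla Q)|+\norm{\eps}_*^2+s .
\]
By \eqref{Istar}, the momentum of $Q+\eps^\sharp$ is $O(s^4)$. It equals $-2(\eps_2^\sharp,\nabla Q)+O(\norm{\eps^\sharp}_2\norm{\nabla\eps^\sharp}_2)$. Hence
\begin{equation}\label{mom}
|(\eps_2,\nabla Q)|+|\mathsf v|\lesssim\delta'\norm{\eps}_*+s .
\end{equation}
Pair the real part of \eqref{f} with $|z|^2Q$ and use $(\Lambda Q,|z|^2Q)=-\norm{zQ}_2^2$. This gives $\iota_\sigma=\beta-b+O(\norm{\eps}_*^2+s)$, which is \eqref{lv2}.

Next pair the imaginary part with $\Lambda Q$. The terms containing $\widetilde\gamma$ and $\beta\Lambda$ vanish by orthogonality. By \eqref{mom},
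\[
(\eps_2,\Lambda Q)_\sigma=2(\eps_1,Q)+(\Re q(\eps),\Lambda Q)+O(\delta'\norm{\eps}_*^2+s).
\]
We now expand $\mathcal E:=\int(|\nabla f|^2-\frac2r|f|^r)=\lambda^{2+2s}E$. The remainder in the expansion of $|f|^r$ is $O(Q^{\alpha-a}|\eps|^{2+a}+|\eps|^r)$. The Gagliardo--Nirenberg inequality for $\eps^\sharp$ gives
\[
\norm{\eps}_r^r\lesssim\delta'(\norm{\nabla\eps}_2^2+s^{10})^{1-\mu/2}+s^{10}\lesssim\delta'\norm{\eps}_*^2+s,
\]
because $s^{-5\mu}\le2$. Therefore
\begin{equation}\label{en}
2(\eps_1,Q)=-\mathcal E+\int|\nabla\eps|^2-\int Q^{\frac4N}\big((1+\tfrac4N)\eps_1^2+\eps_2^2\big)+O(\delta'\norm{\eps}_*^2+s).
\end{equation}
Substituting this, we obtain
\[
(\eps_2,\Lambda Q)_\sigma=H(\eps)-\mathcal E+O(\delta'\norm{\eps}_*^2+s).
\]
The form $H$ is bounded with respect to $\norm{\cdot}_*$. So (SP) implies
\[
H(\eps)\ge c\norm{\eps}_*^2-C\big((\eps_1,Q)^2+b^2+|(\eps_2,\nabla Q)|^2\big).
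\]
By \eqref{en}, we have $|\mathcal E|\le\delta'$ and $(\eps_1,Q)^2\lesssim\delta'(|\mathcal E|+\norm{\eps}_*^2)+s$. Since $\mathcal E\le Cs^9$, \eqref{lv1} follows.
\end{proof}

\section{A monotonicity formula}\label{sec4}
\subsection{The identity}
Set $R=s^{-1/10}$, $k=(\log s)^2$ and
\[
\eta=k\Big(\frac{|y|^2}{R^2}-1\Big),\qquad\chi=\frac1{1+e^\eta},\qquad\psi=1-\chi,\qquad\phi=\frac{R^2}{2k}\log(1+e^{-\eta}).
\]
Then $\nabla\phi=-\chi y$. We also use
\[
h=-y\cdot\nabla\chi=2k\frac{|y|^2}{R^2}\chi\psi,\qquad g=N\psi+h,\qquad\Omega=\{\tfrac R2\le|y|\le2R\}.
\]
Observe that $\chi\psi\sim e^{-|\eta|}$. Outside $\Omega$, the functions $h$, $|y|h$, $\Delta g$, $\nabla\psi$ and $\Delta\psi$ are $O(s^{10}e^{-|y|^2/R^2})$. By \eqref{flat}, $\int e^{-|y|^2/R^2}\rho\,dy\lesssim1$.

Let $\tw=e^{i|y|^2/8}w$ and $J=2j+\frac12y\rho=2\Im(\overline{\tw}\nabla\tw)$. With $\partial_{\rm rad}$ the radial derivative, define
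\[
W=\int\phi\rho,\qquad Z=\int\chi\,y\cdot J+2E,\qquad
D=\int\big(\psi|\nabla w|^2+h|\partial_{\rm rad}\tw|^2\big).
\]
We have $0\le W\lesssim R^2$. Since $\frac14|y||w|\le|\nabla w|+|\partial_{\rm rad}\tw|$,
\begin{equation}\label{Dmass}
\int_\Omega\chi\psi\rho\,dy\lesssim R^{-2}D .
\end{equation}

\begin{lemma}\label{lem:id}
We have $Z\ge-2P$ and
\[
W'=sW+2E-Z,\qquad Z'=(1+s)Z-4D+\cR,
\]
where $\cR=\int\big(\frac{2\alpha}rg|w|^r+\rho\Delta g\big)dy$.
\end{lemma}
\begin{proof}
The inequality follows from $y\cdot J\ge-2|\nabla w|^2$. The formula for $W'$ follows from \eqref{laws}. The function $\tw$ solves
\[
i\partial_\tau\tw+\Delta\tw+\tfrac1{16}|y|^2\tw+|\tw|^\alpha\tw=\tfrac{is}2\tw .
\]
Put $M=\int\chi\,y\cdot J$. Since $\operatorname{div}(\chi y)=N-g$, the virial identity reads
\[
M'-sM=\int\big(4\chi|\nabla\tw|^2-4h|\partial_{\rm rad}\tw|^2+\tfrac14\chi|y|^2\rho\big)-N\alpha P+\cR .
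\]
Now use $4|\nabla w|^2=4|\nabla\tw|^2-y\cdot J+\frac14|y|^2\rho$ and $N\alpha=4-2\mu$ to get
\[
M'-(1+s)M=4E+2\mu P-4D+\cR .
\]
By \eqref{laws}, $2E'-2(1+s)E=-4E-2\mu P$. Adding the two identities completes the proof.
\end{proof}

\subsection{The error term}
Inside the sphere $|y|=R$, the weight $h$ is much larger than $\psi$, and $D$ controls only the radial derivative with weight $h$. For this reason a fixed-time estimate of $\cR$ is not enough, and we use Strichartz' estimate in thin layers.

\begin{lemma}\label{lem:err}
Let $I\subset I_*$ be an interval with $|I|\le2$ on which $|y_0|\le R/4$. Then
\[
\int_I\Big(|\cR|+\int g|w|^rdy\Big)d\tau\le\delta'\int_ID\,d\tau+Cs^4\int_IP\,d\tau+Ck\,\mathbf 1_{|I|<1}.
\]
\end{lemma}
\begin{proof}
Recall that $P\gtrsim1$. On $\Omega$ we have $|\Delta g|\lesssim k^3R^{-2}\chi\psi$, so \eqref{Dmass} takes care of the term $\rho\Delta g$. Let $A_n=\{n\le\eta<n+1\}$ for $n\in\mathbb Z$. Then
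\[
g\lesssim\mathbf 1_{|y|\ge R}+k\sum_{|n|\le k/2}e^{-|n|}\mathbf 1_{A_n}+s^{10}.
\]
By Lemma \ref{lem:mod} and \eqref{flat},
\begin{equation}\label{extsmall}
\norm{w^\sharp}_{L^2(|y|\ge R/2)}+\norm{w}_{L^2(\Omega)}\le\delta'\quad\text{on }I .
\end{equation}

For the region $|y|\ge R$, take a cutoff $\zeta=\zeta(\eta)$ which equals $1$ for $\eta\ge0$ and $0$ for $\eta\le-1$. By \eqref{Dmass} and \eqref{flat}, $\norm{\nabla(\zeta w^\sharp)}_2^2\lesssim D+s^8$. The Gagliardo--Nirenberg inequality yields
\[
\norm{\zeta w}_r^r\lesssim\delta'(D+s^8)^{1-\mu/2}+s^{10}\lesssim\delta'D+s^7 .
\]

Now fix $|n|\le k/2$ and put $A_n^*=A_{n-1}\cup A_n\cup A_{n+1}\subset\Omega$. Let $\zeta_n$ be a translate in $\eta$ of a fixed cutoff, equal to $1$ on $A_n$ and supported in $A_n^*$. We have
\begin{equation}\label{cut}
\cL(\zeta_nw)=-|w|^\alpha\zeta_nw+F_n,\qquad F_n=2\nabla\zeta_n\cdot\nabla w+(\Delta\zeta_n+\tfrac i2y\cdot\nabla\zeta_n)w .
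\end{equation}
Set
\[
a_n=\int_I\int_{A_n}|w|^r,\qquad\Phi_n=k^2\int_I\int_{A_n^*}(R^{-2}|\nabla w|^2+\rho)+\mathbf 1_{|I|<1}.
\]
Then $\norm{F_n}_{L^1L^2}^2\lesssim\Phi_n$ and $\inf_I\norm{\zeta_nw}_2^2\le\Phi_n$. The nonlinear term in \eqref{cut} does not contribute to the derivative of the $L^2$ norm. So $\sup_I\norm{\zeta_nw}_2^2\lesssim\Phi_n$.

Let $\epsilon_0\in(0,1)$ be a small constant. Divide $I$ into consecutive intervals $I_i$ such that $\epsilon_i:=\norm{w}_{L^r(I_i\times A_n^*)}$ equals $\epsilon_0$, except for the last one, where $\epsilon_i\le\epsilon_0$. By \eqref{str},
\[
\norm{\zeta_nw}_{L^r(I_i\times\R^N)}^r\lesssim\sup_I\norm{\zeta_nw}_2^r+\epsilon_i^{pr}+\norm{F_n}_{L^1(I_i,L^2)}^2 .
\]
In the last term we could replace the power $r$ by $2$, because the left side is at most $1$. On the last interval we bound the first term by $C\Phi_n$. On the others we bound it by $\epsilon_i^{pr}$, using \eqref{extsmall}. Summing over $i$ gives
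\[
a_n\le C\epsilon_0^{\alpha r}(a_{n-1}+a_n+a_{n+1})+C\Phi_n .
\]
Fix $\epsilon_0$ so that $C\epsilon_0^{\alpha r}\le\frac1{20}$. Multiply by $e^{-|n|}$, sum over $|n|\le k/2$, and use \eqref{Dmass}. We obtain
\[
\sum_{|n|\le k/2}e^{-|n|}a_n\lesssim k^2R^{-2}\int_ID+e^{-k/2}\int_IP+\mathbf 1_{|I|<1}.
\]
Since $k^3R^{-2}=o(1)$, the lemma follows.
\end{proof}

\subsection{Integration from the scattering time}
By the translation invariance of \eqref{w}, we may assume from now on that $y_0(\tau_*)=0$. The translation does not affect $\cN$, \eqref{Istar}, or the estimates of Section \ref{sec3}.

\begin{proposition}\label{prop:mono}
We have $|y_0|\le R/4$ on $I_*$. For every interval $I\subset[\tau_0+1,\tau_*]$ with $|I|\le1/s$,
\begin{equation}\label{avg}
\int_I(D+sP)\,d\tau\lesssim R^2 .
\end{equation}
\end{proposition}
\begin{proof}
Suppose that $|y_0|\le R/4$ on $[\bar\tau,\tau_*]\subset I_*$. We prove \eqref{avg} for $I\subset[\bar\tau+1,\tau_*]$, and then show that $|y_0|\le R/8$ on $[\bar\tau,\tau_*]$. The proposition follows by continuity.

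\emph{Step 1.} Let $\Pi<\infty$ be the supremum of the integrals of $P$ over subintervals of $[\bar\tau,\tau_*]$ of length at most $1$. We have $Z(\tau_*)\ge-2P(\tau_*)\ge-2$. Integrate the equation for $Z$ backward from $\tau_*$. If $\tau\le\tau_*-1$, divide $[\tau,\tau_*]$ into intervals with lengths in $[1,2]$; otherwise keep a single interval. Lemma \ref{lem:err} gives
\[
Z(\tau)\ge\int_\tau^{\tau_*}e^{-2(\tau'-\tau)}D(\tau')\,d\tau'-Cs^4\Pi-Cke^{\tau-\tau_*}.
\]
Insert this in the equation for $W$ and use $E\le-|E|+Cs^9$. For $\bar\tau\le\tau_1\le\tau_2\le\tau_*$ we get the monotonicity formula
\begin{multline}\label{mono}
W(\tau_2)+\int_{\tau_1}^{\tau_2}\big(2|E|+c\min(1,\tau-\tau_1)D\big)d\tau\\
\le W(\tau_1)+Ck+C(\tau_2-\tau_1)(sR^2+s^4\Pi).
\end{multline}
The function $e^{(1-s)\tau}E$ is nonincreasing. Hence $-E(\tau)\lesssim\int_\tau^{\tau+1}|E|$ if $\tau+1\le\tau_*$, and $-E(\tau)\lesssim|E(\tau_*)|\lesssim1$ otherwise. So \eqref{mono} implies $|E|\lesssim R^2+s^4\Pi$. By \eqref{laws},
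\begin{equation}\label{PE}
\mu\int_IP\le2\sup_I|E|+\int_I|E| .
\end{equation}
Thus $s\Pi\lesssim R^2+s^4\Pi$, that is, $\Pi\lesssim R^2/s$. We can therefore drop $s^4\Pi$ from \eqref{mono}. Now \eqref{avg} follows from \eqref{mono} and \eqref{PE}.

\emph{Step 2.} Let $\chi_1$ be a smooth cutoff at scale $R$, equal to $1$ for $|y|\le R$ and to $0$ for $|y|\ge2R$. Put $X=\int\chi_1y\rho\,dy$, and let $A$ be the Jacobian matrix of $\chi_1y$. By Lemma \ref{lem:mod},
\begin{equation}\label{XW}
X=m_0y_0+O(\delta'R),\qquad W=m_0\big(\phi(0)-\tfrac12|y_0|^2\big)+O(\delta'R^2).
\end{equation}
By \eqref{laws},
\[
X'-(s+\tfrac12)X=\tfrac12\int(y\cdot\nabla\chi_1)y\rho+2\int Aj .
\]
The first integral is $O(\delta'R)$ by \eqref{extsmall}. An integration by parts and \eqref{flat} show that $\int A\,\overline{w^\flat}\nabla w=O(s^4)$. Together with \eqref{Istar}, this gives
\[
\int Aj=\Im\int(A-\mathrm{Id})\overline{w^\sharp}\,\nabla w+O(s^4)=O(\delta'\sqrt D+s^4),
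\]
since $A-\mathrm{Id}$ is bounded and supported in $|y|\ge R$. Integrating backward from $\tau_*$ and using \eqref{avg}, we obtain
\[
|X(\tau)|\lesssim\delta'R+\delta'\int_\tau^{\tau_*}e^{-(\tau'-\tau)/2}(R+\sqrt D)\,d\tau'\lesssim\delta'R
\]
for $\bar\tau+1\le\tau\le\tau_*$. Hence $|y_0|\le\delta'R$ for these $\tau$.

For the remaining times, let $\tau_2=\min(\bar\tau+1,\tau_*)$. By \eqref{mono}, $W(\tau)\ge W(\tau_2)-o(R^2)$ on $[\bar\tau,\tau_2]$. Then \eqref{XW} gives $|y_0(\tau)|^2\le|y_0(\tau_2)|^2+\delta'R^2\le(R/8)^2$.
\end{proof}

\section{Radiation of the excess mass}\label{sec5}
Proposition \ref{prop:mono} provides many time intervals on which little dissipation occurs. We show that on such an interval almost no mass beyond $m_0$ can be retained.

\begin{proposition}\label{prop:rad}
Let $I=[\tau_1,\tau_1+4k]\subset I_*$ satisfy
\begin{equation}\label{quiet}
\int_I(D+sP)\,d\tau\le s^{2/3}.
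\end{equation}
Then $\cN(\tau)\le m_0+2\delta$ for some $\tau\in I$.
\end{proposition}
\begin{proof}
Since $P\sim\lambda^{-2}\gtrsim1$, the $\sigma$-length $\Sigma$ of $I$ is $O(s^{-1/3})$. The $\sigma$-length of any subinterval is at least a constant times its $\tau$-length. Fix $\tau_1'\in[\tau_1,\tau_1+1]$ such that $\lambda(\tau_1')\gtrsim s^{1/6}$.

\emph{Step 1: $b$ is positive.} Use \eqref{lv1} to bound the right side of \eqref{lv2}, and integrate. As $|b|+|\iota|\le\delta'$ and $s\Sigma=o(1)$, we get
\begin{equation}\label{lam}
\Big|\log\frac{\tl(\sigma')}{\tl(\sigma'')}-\int_{\sigma'}^{\sigma''}b\,d\sigma\Big|\le\frac12\int_{\sigma'}^{\sigma''}|b|\,d\sigma+1
\end{equation}
for all $\sigma'<\sigma''$ corresponding to times in $I$. Since $\lambda\lesssim1$, the function $\log\tl=\log\lambda-\tau/2$ decreases by at least $k/4$ between $\tau_1'$ and $\tau_1+k$. By \eqref{lam}, $b\ge1/\Sigma$ at some time in between. As long as $b\ge s^{1/2}$, \eqref{lv1} gives $(1/b)_\sigma\le C$, and so $1/b\lesssim\Sigma$. By continuity,
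\begin{equation}\label{bpos}
b\gtrsim s^{1/3},\qquad c\norm{\eps}_*^2\le b_\sigma+Cb^2\qquad\text{on }[\tau_1+k,\tau_1+4k].
\end{equation}

\emph{Step 2: $b$ becomes small.} Let $b_0>0$ be a small number depending on $\delta$. We claim that, if $s$ is small, then $b\le b_0$ at some time $\tau_3\in[\tau_1+2k,\tau_1+3k]$.

Suppose that this fails for a sequence of solutions with $s\to0$. We omit the index of the sequence. Let $\tau_2=\tau_1+2k$ correspond to $\sigma=0$, and put
\[
l(\sigma)=\frac{\tl(\sigma)}{\tl(0)},\qquad t(\sigma)=\int_0^\sigma l^2,\qquad z_0(\sigma)=\int_0^\sigma l\,\mathsf v .
\]
As in \eqref{v}, the function
\[
v(t(\sigma),z)=e^{-s(\tau-\tau_2)}l^{-\frac2\alpha}e^{i\gamma}(Q+\eps)\Big(\sigma,\frac{z-z_0}l\Big)
\]
solves $i\partial_tv+\Delta v+e^{\mu(\tau-\tau_2)}|v|^\alpha v=0$. We have $0\le\tau-\tau_2\lesssim\sigma$, and the range of $\sigma$ on which $b>b_0$ exhausts $[0,\infty)$.

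By Proposition \ref{prop:lv}, along a subsequence, $\log l$, $z_0$ and $e^{i\gamma}$ converge locally uniformly on $[0,\infty)$. By \eqref{lam}, the limit satisfies $l(\sigma'')\le e\cdot e^{-b_0(\sigma''-\sigma')/2}l(\sigma')$ for $\sigma'<\sigma''$. Therefore $T=t(\infty)$ is finite, $l\to0$, and $T-t\lesssim l^2/b_0$.

On compact subintervals of $[0,T)$, the part of $v$ coming from $w^\sharp$ is bounded in $H^1$, and the part coming from $w^\flat$ tends to $0$ in $Y$. The equation bounds $\partial_tv$ in $H^{-1}_{\rm loc}$. Thus a subsequence converges in $C_tL^2_{\rm loc}$ to a solution $v_\infty\in L^\infty_{\rm loc}([0,T),H^1)$ of the mass-critical equation. By uniqueness in this class \cite{Caz}, it is a strong $H^1$ solution. We have $\norm{v_\infty}_2^2\le m_0+4\delta$, and Lemma \ref{lem:mod} gives $\norm{\nabla v_\infty}_2\sim1/l$. So $v_\infty$ blows up at $T$, and $\sqrt{T-t}\norm{\nabla v_\infty}_2$ is bounded. This contradicts Theorem \ref{thm:MR} and proves the claim.

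If $b_\sigma>b$ held throughout $[\tau_1+k,\tau_3]$, we would have $b(\tau_1+k)\le e^{-ck}$, contrary to \eqref{bpos}. Let $\tau_4$ be the last time in this interval at which $b_\sigma\le b$. Denote values at $\tau_4$ by the subscript $4$, with $\eps(\tau_4)$ written in full. Then
\begin{equation}\label{t4}
b_4\le b_0,\qquad\norm{\eps(\tau_4)}_*^2\lesssim b_4,\qquad\lambda_4\gtrsim s^{1/6}.
\end{equation}
For the last bound, note that $\lambda\lesssim\lambda_4$ on $[\tau_4,\tau_4+1]$ by \eqref{lam}, so that $\lambda_4^{-2}\lesssim\Sigma$.

\emph{Step 3: the inner part.} Let $G=\int\chi|y|\rho\,dy\lesssim R$. By \eqref{laws},
\[
G'-(s+\tfrac12)G=-\tfrac12\int h|y|\rho+2\int(\chi-h)\frac y{|y|}\cdot j .
\]
The terms with $h$ are $O(D+sP)$ by \eqref{Dmass}. Since $Q$ is real, $f=Q+\eps$ satisfies $|\Im(\overline f\nabla f)|\le|f||\nabla\eps|+|\eps||\nabla Q|$. Hence $\int\chi|j|\lesssim\lambda^{-1}\norm{\eps}_*$. We integrate backward from $\tau_1+4k\ge\tau_4+k$ and use \eqref{quiet}:
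\[
G_4\lesssim Re^{-k/2}+s^{2/3}+\lambda_4\int\frac{\tl}{\tl_4}\norm{\eps}_*\,d\sigma ,
\]
where the integral is over the times in $[\tau_4,\tau_1+4k]$. Put $B=\int_{\sigma_4}^\sigma b$. By \eqref{lam} and \eqref{bpos},
\[
\tl/\tl_4\lesssim e^{-B/2},\qquad\norm{\eps}_*\le b+\norm{\eps}_*^2/b\lesssim(\log b)_\sigma+Cb .
\]
We have $\int e^{-B/2}b\,d\sigma\le2$. Since $\log b<0$, an integration by parts gives $\int e^{-B/2}(\log b)_\sigma d\sigma\le|\log b_4|$. In view of \eqref{t4},
\[
G_4\lesssim\lambda_4|\log b_4| .
\]
It follows from this and Lemma \ref{lem:mod} that $|y_0(\tau_4)|\lesssim\lambda_4|\log b_4|$.

Let $\varrho=|\log b_4|^2$. The region $|y|\ge\lambda_4\varrho$ contributes $O(|\log b_4|^{-1})$ to $\int\chi\rho$. The complementary region corresponds to a subset of $\{|z|\le2\varrho\}$. There we have
\[
\int_{|z|\le2\varrho}|\eps|^2dz\lesssim\varrho^3\norm{\eps}_*^2\lesssim\varrho^3b_4 ,
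\]
by the fundamental theorem of calculus along rays. Also $\lambda_4^{-2s}=1+o(1)$. We conclude that
\begin{equation}\label{inner}
\norm{\chi w(\tau_4)}_2^2\le\int\chi\rho\,dy\le m_0+C|\log b_0|^{-1}+o(1).
\end{equation}

\emph{Step 4: the outer part.} The function $\psi w$ satisfies \eqref{cut} with $\psi$ in place of $\zeta_n$. Call the corresponding source $F$. By \eqref{Dmass}, $\norm{F}_2^2\lesssim D+sP$. By Lemma \ref{lem:err} and \eqref{quiet}, $\int_I\int\psi|w|^r\lesssim s^{2/3}$. Applying \eqref{str} on $O(k)$ unit intervals, we get
\[
\norm{\psi w(\tau_4)-V(\tau_4-\tau_1')[\psi w(\tau_1')]}_2\lesssim ks^{1/3}.
\]
Moreover, $\norm{\psi w(\tau_1')}_{\dot H^{1/4}}\le\norm{w(\tau_1')}_Y+\norm{\chi w(\tau_1')}_{H^1}\lesssim s^{-1/6}$. Since $\cN(f)\le\nu^{-1/2}\norm{f}_{\dot H^{1/4}}^2$ and $\tau_4-\tau_1'\ge k-1$, \eqref{lin} gives
\[
\cN\big(V(\tau_4-\tau_1')[\psi w(\tau_1')]\big)\lesssim s^{-11}e^{-k/5}=o(1).
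\]
Thus $\cN(\psi w(\tau_4))=o(1)$. Combine this with \eqref{inner}. Choosing first $b_0$ and then $s$ small, we obtain $\cN(\tau_4)\le m_0+2\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Put $L=s^{-9/10}$. If $\tau\le\tau_0+L+1$, then $\cN(\tau)\le e^{s\tau}(m_0+\delta)\le m_0+2\delta$ by \eqref{init}. Let $\tau_0+L+1<\tau\le\tau_*$. By \eqref{avg} and the pigeonhole principle, $[\tau-L,\tau]$ contains an interval $I$ of length $4k$ with
\[
\int_I(D+sP)\lesssim kR^2/L=ks^{7/10}.
\]
So \eqref{quiet} holds, and $\cN\le m_0+2\delta$ at some time in $[\tau-L,\tau]$. Finally, \eqref{N'} and \eqref{avg} yield
\[
\cN(\tau)\le m_0+2\delta+CsL+Cs^5(L+R^2/s)\le m_0+3\delta .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec6}
We now fix $\delta$ and $s$, and allow constants to depend on them. For each $u_0\in B_\delta$, the objects $w$, $\cN$ and $\tau_*$ are those of its normalization. Let
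\[
\mathcal G=\{u_0\in B_\delta:\cN(\tau)\le m_0+3\delta\text{ for }0\le\tau<\tau_*\}.
\]

The set $\mathcal G$ is closed in $B_\delta$. Indeed, if $\tau<\tau_*(u_0)$, then $\norm{w}_Y>\kappa$ on $[0,\tau]$. By continuous dependence, $\tau<\tau_*$ also for all nearby data.

The set $\mathcal G\cap S_+$ is open. To see this, let $u_0\in\mathcal G\cap S_+$ and $\tau_1=\tau_*(u_0)+1$. Lemma \ref{lem:small} gives $\norm{w(\tau_1)}_Y<\kappa$, and $P\le1$ on $[\tau_1-1,\tau_1]$. By \eqref{N'}, $\cN<m_0+4\delta$ on $[0,\tau_1]$. Both strict inequalities persist for nearby data. For such data $\tau_*\le\tau_1$, so they belong to $S_+$, and they belong to $\mathcal G$ by Proposition \ref{prop:key}.

Since $0\in\mathcal G$ and $\cU_\delta$ is connected, we obtain $\cU_\delta\subset\mathcal G$, and hence $\overline{\cU_\delta}\subset\mathcal G$.

Let $u_0\in\mathcal G$. On $[0,\tau_*)$, \eqref{init} and \eqref{flat} give $K=E+P\le C+CK^{1-\mu/2}$. As $\mu>0$, this bounds $K$, and then \eqref{flat} bounds $\norm{w}_Y$. For $\tau\ge\tau_*$ we use Lemma \ref{lem:small}. Altogether,
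\begin{equation}\label{upper}
\sup_{\tau\ge0}\norm{w(\tau)}_Y\le C(N,p).
\end{equation}
Now use the identities
\begin{equation}\label{back}
\norm{u(t)}_q=t^{-\frac1\alpha+\frac N{2q}}\norm{w(\tau)}_q,\qquad\norm{x\fu(t)}_2=2t^{\frac{1-s}2}\norm{\nabla w(\tau)}_2 .
\end{equation}
They prove the theorem for normalized data and $t\ge1$. The general case follows by scaling.\qed

\section{Proofs of Theorem \ref{thm1} and Corollary \ref{cor}}\label{sec7}
\begin{proof}[Proof of Theorem \ref{thm1}]
We may assume that the threshold datum $u_0$ is normalized. We have $u_0\in\mathcal G$ and $\tau_*=\infty$. By \eqref{upper} and Lemma \ref{lem:mod},
\begin{equation}\label{two}
\norm{w(\tau)}_Y\sim\norm{\nabla w(\tau)}_2\sim\norm{w(\tau)}_r\sim1\qquad(\tau\ge\tau_0).
\end{equation}
The space $Y$ embeds into $L^q$ for all $q$ in (1), and into $L^{q_1}$ with $q_1=\frac{4N}{2N-1}<r$. By H\"older's inequality, \eqref{two} implies $\norm{w}_q\sim1$. So \eqref{back} gives (1) and the first half of (2).

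Let $T(t,\varrho)=\int_{|x|\ge\varrho}|\fu(t)|^2dx$ and $\theta_1=\theta-\frac14>0$. Let $A$ be a large constant, and let $w_A$ be the part of $w$ with $|\xi|\ge1/(2A)$. By the Gagliardo--Nirenberg and Sobolev inequalities,
\[
1\lesssim\norm{w}_r\lesssim\norm{w_A}_2^{1-\theta}+A^{-\theta_1}.
\]
Hence $c\le\norm{w_A}_2^2\le CA^2$, with $c$ independent of $A$. Put $t_\varrho=A^2\varrho^2$. For large $\varrho$, \eqref{dict} gives
\[
ct_\varrho^{-s}\le T(t_\varrho,\varrho)\le CA^2t_\varrho^{-s}.
\]
On the other hand, \eqref{flux} and \eqref{two} give, for $t\ge t_\varrho$,
\[
|T(t,\varrho)-T(t_\varrho,\varrho)|\lesssim\int_{t_\varrho}^\infty t'^{-s}\Big(\frac\varrho{\sqrt{t'}}\Big)^{\theta_1}\frac{dt'}{t'}\lesssim A^{-\theta_1}t_\varrho^{-s}.
\]
Fixing $A$ large, we conclude that
\begin{equation}\label{tail}
T(t,\varrho)\sim\varrho^{-2s}\qquad\text{for }\varrho_0\le\varrho\le\sqrt t/A ,
\end{equation}
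where $\varrho_0$ is a large constant. For all $\varrho$ we also have
\begin{equation}\label{tail2}
T(t,\varrho)\le\min\big(\norm{u_0}_2^2,\ Ct^{1-s}\varrho^{-2}\big).
\end{equation}
Therefore $\norm{|x|^s\fu(t)}_2^2=2s\int_0^\infty\varrho^{2s-1}T(t,\varrho)\,d\varrho\sim\log t$. This completes (2).

Let $\tau_0\le\tau_1\le\tau_2\le\tau_1+1$ and $t_i=e^{\tau_i}$. By \eqref{str} and \eqref{two},
\[
\norm{\fu(t_2)-\fu(t_1)}_2=t_2^{-s/2}\norm{w(\tau_2)-V(\tau_2-\tau_1)w(\tau_1)}_2\lesssim t_1^{-s/2}.
\]
Summing a geometric series, we find $u_+\in L^2$ with $\norm{\fu(t)-u_+}_2\lesssim t^{-s/2}$. Letting $t\to\infty$ in \eqref{tail} gives the stated tail of $u_+$. Finally, compare this tail with \eqref{tail2} at $\varrho=A_1\sqrt t$. We get
\[
\norm{\fu(t)-u_+}_2\ge(cA_1^{-s}-CA_1^{-1})t^{-s/2},
\]
and the bracket is positive for large $A_1$. This proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
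Choose $a>1$ with $a^2m_0<m_0+\delta$. The function $aQ$ has negative energy for $p=1+\frac4N$, and hence for all nearby $p$. So $aQ\notin S_+$ (see \cite[Section 3]{Ma1}). Since $\ell(aQ)^2\to a^2m_0$ as $s\to0$, we have $\ell_c^2<m_0+\delta$ for small $s$. If $\ell(u_0)\le\ell_c$, then the segment $\{a'u_0:0\le a'<1\}$ lies in $S_+\cap B_\delta$ by the definition of $\ell_c$. Thus $u_0\in\overline{\cU_\delta}$, and both theorems apply.
\end{proof}

\end{document}
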